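\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbB}{\mathbb B}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
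\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\HT}{\mathrm{HT}}

\title{Torsion Galois representations over CM fields and modular symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Galois representations attached to the integral
cohomology of the locally symmetric spaces of $\GL_n$ over a CM field. Fix an
imaginary CM field $F$, with maximal totally real subfield $F^+$ and complex
conjugation $c$, an integer $n\ge 2$, and a prime $p$. The spaces in question are
\[ X^U_{\GL_n}=\GL_n(F)\backslash\GL_n(\bbA_F)/\bbR_{>0}U_\infty U, \]
where $U_\infty$ is the standard maximal compact subgroup at infinity and
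$U=\prod_wU_w$ is open in $\prod_w\GL_n(\cO_{F_w})$. As in \cite{NT16}, we take
$U$ to be \emph{small}: its elements are congruent to $1$ modulo some integer
$N\ge3$ prime to $p$. Let $S=S^c$ be a finite set of finite places of $F$ that
contains the places above $p$, those ramified over $F^+$, and those where
$U_w\ne\GL_n(\cO_{F_w})$.\footnote{This is the convention of
\cite[\S5.1]{NT16}, under which the main theorems of that paper are proved. Its
introduction does not repeat the conditions involving $F/F^+$.}

For $w\notin S$, let $T_w^j$ be the double coset of
$\diag(\varpi_w,\dots,\varpi_w,1,\dots,1)$, with $j$ entries $\varpi_w$. These
operators and the $(T_w^n)^{-1}$ generate the unramified Hecke algebra $\bbT^S$
over $\bbZ_p$. We put
\[ P_w(X)=\sum_{j=0}^n(-1)^jq_w^{j(j-1)/2}T_w^jX^j\in\bbT^S[X]. \]
Let $\cO$ be the ring of integers in a finite extension of $\bbQ_p$, and let $L$
be a finite free $\cO$-module with a continuous action of
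$U_p=\prod_{w\mid p}U_w$. The main examples are the lattices
$M_{\boldsymbol\lambda}$ in algebraic representations. Then $L$ defines a local
system, and the \emph{derived Hecke algebra} of Newton and Thorne is the finite
$\cO$-algebra
\[ \bbT^S(U,L)=\operatorname{im}\Bigl(\bbT^S\otimes_{\bbZ_p}\cO\to
   \End_{\mathbf D(\cO)}\bigl(R\Gamma(X^U_{\GL_n},L)\bigr)\Bigr). \]

Scholze \cite[Theorem 5.4.1]{Sch15} constructed group determinants with values
in the Hecke algebras that act on cohomology groups, modulo an ideal of bounded
nilpotence degree. In particular each maximal ideal $\fm$ has a residual
representation $\overline\rho_\fm$, and $\fm$ is called \emph{non-Eisenstein} if
$\overline\rho_\fm$ is absolutely irreducible. For such $\fm$, Newton and Thorne
\cite[Theorem 1.3]{NT16} obtained a representation over
$\bbT^S(U,M_{\boldsymbol\lambda})_\fm/I$ with $I^4=0$, provided that $F/F^+$ is
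unramified above $p$. They reached $I=0$ for regular weights that are small
relative to $p$, with $F$ and $U$ unramified at $p$ \cite[Theorem 1.4]{NT16}.
Caraiani, Gulotta, Hsu, Johansson, Mocz, Reinecke and Shih \cite{CGH20} reached
$I=0$ when $p$ splits completely in $F$. We give a short proof of a statement
that includes these results.

\begin{theorem}\label{thm_main}
There is a continuous $n$-dimensional group determinant $D$ of $G_{F,S}$ over
$\bbT^S(U,L)$ with $D(1-X\Frob_w)=P_w(X)$ for all $w\notin S$. Hence, for each
non-Eisenstein maximal ideal $\fm$, there is a continuous representation
\[ \rho_\fm:G_{F,S}\to\GL_n\bigl(\bbT^S(U,L)_\fm\bigr) \]
with $\det(1-X\rho_\fm(\Frob_w))=P_w(X)$ for all $w\notin S$.
\end{theorem}

Let us explain how the proof differs from its predecessors. Following
\cite{HLTT16}, they all regard $M=\Res^F_{F^+}\GL_n$ as a Levi subgroup of
$G=U(n,n)$, and find the cohomology of $M$ in the Borel--Serre boundary of a
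locally symmetric space $X_G^K$. This has two costs. First, one obtains only the
interior cohomology of $X^U_{\GL_n}$, so the boundary of that space must be
analysed as well. Second, the boundary cohomology of $X_G^K$ is an extension,
built from $H^*(X_G^K)$ and $H_c^{*+1}(X_G^K)$, and this produces a nilpotent
ideal. The two results with $I=0$ remove one side of the extension by deep
vanishing theorems. Recent work on local-global compatibility
\cite{Hev26,AHTW26} also passes through the boundary.

We use instead the space
\[ Y=\GL_n(F)\backslash\GL_n(\bbA_F)/U_\infty U\;\cong\;X^U_{\GL_n}\times\bbR_{>0}, \]
which maps properly to $X_G^K$, and the following elementary fact.

\begin{theorem}\label{thm_split}
Let $A$ be a finite $\bbZ_p[U_p]$-module. For the level $K$ defined in
\S\ref{sec_groups}, there is a Hecke-equivariant injection
\[ \Eis:H_c^*(Y,A)\to H_c^*(X_G^K,A). \]
A left inverse is given by pullback along $Y\to X_G^K$.
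\end{theorem}

The map $\Eis$ is a pseudo-Eisenstein series. Its left inverse need not respect
Hecke operators, but we only need injectivity. For a modular curve, the
corresponding fact is that a horocycle high in the cusp $\infty$ meets the
geodesic from $0$ to $\infty$ exactly once, as long as these two cusps are
inequivalent. Ash and Borel \cite{AB90} used Levi subgroups in this way to
construct non-zero modular symbols, and Rohlfs and Speh \cite{RS01} studied
pseudo-Eisenstein classes. Theorem \ref{thm_split} develops these ideas in all
degrees and with torsion coefficients. We know of no earlier application of them
to Galois representations.

Three further steps give Theorem \ref{thm_main}.
\begin{itemize}
\item The Hecke algebra of $H_c^*(X_G^K,A)$ carries a $2n$-dimensional
determinant. We deduce this from Scholze's results at infinite level. The idea of
descending his \v Cech complex before taking cohomology is due to Newton and
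Thorne \cite[\S5.4]{NT16}; here it takes the form of one double complex.
\item One extracts an $n$-dimensional factor by twisting. The idea comes from
\cite{HLTT16} and \cite[\S5.3]{Sch15}. We give a version that uses only the
cyclotomic $\bbZ_p$-extension.
\item The derived Hecke algebra acts faithfully on the product of the groups
$H^*(X^U_{\GL_n},L/\pi^r)$, where $\pi$ is a uniformizer of $\cO$. This lets us
carry out all the other steps with cohomology groups.
\end{itemize}
The proof therefore needs no boundary cohomology for either group, no integral
theory of algebraic representations, no derived categories of equivariant sheaves
or smooth representations, and neither of the two vanishing theorems. Its only
deep input is the work of Scholze recalled in Theorem \ref{thm_scholze}, on which
the earlier proofs also rest.

Section \ref{sec_prelim} contains the algebra. In \S\ref{sec_spaces} we prove
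Theorem \ref{thm_split}, and in \S\ref{sec_galois} we prove Theorem
\ref{thm_main}.

\subsection{Notation}

The group $G_{F,S}$ is the Galois group of the maximal extension of $F$
unramified outside $S$. At a finite place $w$ we have a uniformizer $\varpi_w$,
the order $q_w$ of the residue field, and a geometric Frobenius element
$\Frob_w$. The $p$-adic cyclotomic character $\epsilon$ thus satisfies
$\epsilon(\Frob_w)=q_w^{-1}$. A \emph{finite} module for a profinite group has
finite cardinality and a continuous action. We write $\bbA=\bbA_{F^+}$. For an
algebraic group $H$ over $F^+$, we write $H(\bbA)=H_\infty\times H^\infty$, and
$H^S\subset H^\infty$ is the factor away from the places below $S$.

\section{Preliminaries}\label{sec_prelim}

\subsection{Homological algebra}

\begin{lemma}\label{lem_derived}
Let $t$ be an endomorphism in $\mathbf D(\cO)$ of a perfect complex $C$. If $t$
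kills $H^*(C\otimes^\bbL\cO/\pi^r)$ for every $r\ge1$, then $t=0$.
\end{lemma}

\begin{proof}
Functorially in $C$, we have
\[ \Ext^i(\cO/\pi^r,C)=H^{i-1}(C\otimes^\bbL\cO/\pi^r),\qquad
   \Ext^i(\cO,C)\hookrightarrow\prod_rH^i(C\otimes^\bbL\cO/\pi^r). \]
So $t\circ f=0$ for every morphism $f$ from a shift of $\cO$ or $\cO/\pi^r$ to
$C$. Since $\cO$ is a discrete valuation ring, $C$ is a finite direct sum of such
shifts.
\end{proof}

\subsection{Group determinants}

A $d$-dimensional determinant of a group $\cG$ over a commutative ring $R$ is a
multiplicative polynomial law $D:R[\cG]\to R$, homogeneous of degree $d$. It is
continuous if the coefficients of $D(1-Xg)$ are continuous functions of $g$.
Determinants can be dualized, and twisted by characters. We use the following
results of Chenevier \cite{Che14}.
\begin{enumerate}
\item[(D1)] (Amitsur's formula; Lemma 1.12 and Corollary 1.14.) The coefficients
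of $D(1-\sum_iX_ig_i)$ are universal integer polynomials in those of the
$D(1-Xg)$, where $g$ runs over words in the $g_i$. Moreover $D$ is defined over
any subring that contains the coefficients of all the $D(1-Xg)$.
\item[(D2)] (\S1.17.) Let $\ker D$ be the set of $x\in R[\cG]$ such that
$D(1+xy)=1$ for all $y$ in all scalar extensions of $R[\cG]$. It is a two-sided
ideal, $D$ factors through the quotient, and each element $x$ of the quotient is
a root of $D(X-x)$.
\item[(D3)] (Gluing; a consequence of (D1), cf.\ Example 2.32.) Let $R$ be a
closed subring of a product of discrete rings $R_i$, and let $D_i$ be continuous
$d$-dimensional determinants over the $R_i$. If $(D_i(1-Xg))_i\in R[X]$ for a
dense set of $g$, then the $D_i$ come from a continuous determinant over $R$.
\item[(D4)] (Theorem 2.22.) Over a complete Noetherian local ring with finite
residue field, a continuous determinant whose reduction is absolutely
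irreducible comes from a continuous representation.
\end{enumerate}

The next lemma separates two factors that behave differently under twisting. Let
$R$ be a commutative $\bbZ_p$-algebra of finite cardinality, and let $\cP$ be the
finite set of polynomials in $1+XR[X]$ of degree $n$ with invertible leading
coefficient.

\begin{lemma}\label{lem_separate}
Let $\cG$ be a profinite group, $\Delta$ a continuous $2n$-dimensional
determinant of $\cG$ over $R[[T]]$, and $\chi:\cG\to(1+T)^{\bbZ_p}$ a non-trivial
continuous character. Call $(P,Q)\in\cP^2$ a \emph{factorization at $g$} if
\[ \Delta(1-Xg)=P(X)\,Q(\chi(g)X). \]
Suppose that a dense set of $g\in\cG$ admit a factorization. Then there is a
continuous $n$-dimensional determinant $D$ over $R$ such that $D(1-Xg)=P(X)$
whenever $\chi(g)\ne1$ and $(P,Q)$ is a factorization at $g$.
\end{lemma}

\begin{proof}
We may assume that $R$ is local, with residue field $k$. Then $R((T))$ is local
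with residue field $k((T))$. Any $u\ne1$ in $(1+T)^{\bbZ_p}$ has image
transcendental over $k$. Hence $1-u$ is a unit in $R((T))$, and $P(X)$ and
$Q(uX)$ are comaximal in $R((T))[X]$ for all $P,Q\in\cP$. It follows that a
factorization at $g$ is unique if $\chi(g)\ne1$. Every $g$ has a factorization,
since $\cP^2$ is finite and each pair imposes a closed condition on $g$.

\emph{An idempotent.} Extend $\Delta$ to $R((T))$ and put
$\cA=R((T))[\cG]/\ker\Delta$. Choose $\gamma\in\cG$ with $\chi(\gamma)\ne1$. As
$R$ is finite, all members of $\cP$ divide $X^a-1$ for some $a\ge1$. So
$\Delta(X-\gamma)$ divides $(X^a-1)(X^a-\chi(\gamma)^a)$. Replace $\gamma$ by
$\gamma^a$ and put $u=\chi(\gamma)$. By (D2), $(\gamma-1)(\gamma-u)=0$ in $\cA$.
Thus $e=(\gamma-u)/(1-u)$ is an idempotent, and
\begin{equation}\label{eqn_powers}
\gamma^i=e+u^i(1-e)\qquad(i\ge0).
\end{equation}
Given $g\in\cG$, some pair $(P_g,Q_g)$ is a factorization at $g\gamma^i$ for
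infinitely many $i$. The polynomial identity
\[ \Delta\bigl(1-Xg(e+y(1-e))\bigr)=P_g(X)\,Q_g(\chi(g)yX) \]
then holds for infinitely many values $y=u^i$. Their differences are units, so it
holds identically in $y$. Taking $y=1$ shows that $(P_g,Q_g)$ is a factorization
at $g$. Taking $y=0$ gives
\begin{equation}\label{eqn_Pg}
P_g(X)=\Delta(1-Xge).
\end{equation}

\emph{The idempotent is central.} By (D1), the polynomial
$P_g((1-u)X)=\Delta(1-Xg\gamma+uXg)$ is continuous in $g$. Since $\cP$ is finite,
$P_g$ is locally constant, and then so is $Q_g$. Both factor through a finite
quotient $\overline\cG$ of $\cG$. Therefore $\Delta(1-Xg)$ depends only on the
image of $g$ in $\overline\cG\times(1+T)^{\bbZ_p}$. By (D1) and (D2), so does the
image of $g$ in $\cA$. Hence $\gamma^i$ is central in $\cA$ for
$i=\#\overline\cG$, and $e$ is central by \eqref{eqn_powers}.

It follows that $D(x)=\Delta(xe+1-e)$ is a multiplicative polynomial law, and
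$D(1-Xg)=P_g(X)$ by \eqref{eqn_Pg}. On scalars, $D(t)=P_1(1-t)$ is a
multiplicative polynomial of degree $n$ with invertible leading coefficient, so
it equals $t^n$. Thus $D$ is an $n$-dimensional determinant. It is defined over
$R$ by (D1), and it is continuous because $P_g$ is locally constant.
\end{proof}

\section{Arithmetic locally symmetric spaces}\label{sec_spaces}

In this section we fix a finite $\bbZ_p[U_p]$-module $A$ and prove Theorem
\ref{thm_split}.

\subsection{Groups and level subgroups}\label{sec_groups}

Write $V=F^{2n}=W\oplus W'$, where $W$ and $W'$ are spanned by the first and the
last $n$ basis vectors. Let $G$ be the unitary group over $F^+$ defined by
\[ {}^tgJ_ng^c=J_n,\qquad J_n=\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix}. \]
Let $P$ be the stabilizer of $W$, and $M$ the stabilizer of both $W$ and $W'$. We
identify $M$ with $\Res^F_{F^+}\GL_n$ through its action on $W'$, and write
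$b\mapsto\overline b$ for the projection $P\to M$. Let $e$ be the projector of
$V$ onto $W'$ along $W$. Its centralizer in $G$ is $M$.

The $\bbQ$-vector space $V$ has a positive definite inner product and a
$G$-invariant symplectic form,
\[ (x,y)=\tr_{F/\bbQ}({}^txy^c),\qquad\psi(x,y)=(x,J_ny). \]
The subspaces $W$ and $W'$ are orthogonal for the first and Lagrangian for the
second. As $J_n$ is an isometry, $|\psi(x,y)|\le\|x\|\,\|y\|$. Let
$\bbB\subset V\otimes_\bbQ\bbR$ be the open unit ball. Its stabilizer
$K_\infty\subset G_\infty$ is a maximal compact subgroup, with
$G_\infty=P_\infty K_\infty$ and $P_\infty\cap K_\infty=U_\infty$. If
$\mathfrak d$ is the different of $F/\bbQ$, the lattice
$\Lambda=(\mathfrak d^{-1})^{\oplus n}\oplus\cO_F^{\oplus n}$ is self-dual for
$\psi$. We put $\widehat\Lambda=\Lambda\otimes\widehat\bbZ$.

Choose an ideal $\fn\subset pN\cO_{F^+}$ supported at the places below $S$. Let
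$K(\fn)\subset G^\infty$ be the group of elements that preserve $\widehat\Lambda$
and act trivially on $\widehat\Lambda/\fn\widehat\Lambda$. We take $\fn$ so
divisible that $M^\infty\cap K(\fn)$ lies in $U$ and acts trivially on $A$, and
we define
\[ K=U\cdot K(\fn). \]
Letting $K(\fn)$ act trivially makes $A$ a $K_p$-module. The group $K$ has the
following properties.
\begin{enumerate}
\item[(K1)] It acts trivially on $\widehat\Lambda/N\widehat\Lambda$, so it is
neat. The factor $K^S$ is independent of $A$. It is a product of hyperspecial
subgroups, since $\mathfrak d$ is locally generated by an element of $F^+$
outside $S$. In particular $G^S=P^SK^S$.
\item[(K2)] If $b\in K\cap P^\infty$, then $\overline b\in U$, and $b$ and
$\overline b$ act in the same way on $A$.
\item[(K3)] Each $k\in K_p$ is block diagonal on $\Lambda/p\Lambda$. Hence
$kW_p\cap W'_p=0$, where the subscript denotes $\otimes_\bbQ\bbQ_p$.
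\end{enumerate}

\subsection{Cochains and Hecke operators}

Put $X_G=G_\infty/K_\infty=P_\infty/U_\infty$ and $X_M=M_\infty/U_\infty$. There
is an inclusion $X_M\subset X_G$, and a projection $X_G\to X_M$ which we again
denote by a bar. We consider the manifolds
\[ X_G^K=G(F^+)\backslash(X_G\times G^\infty/K),\qquad
   Y=M(F^+)\backslash(X_M\times M^\infty/U). \]

A singular cochain on $X_G^K$ with coefficients in $A$ is an $A$-valued function
$\phi(\sigma,g)$ of a singular simplex $\sigma$ of $X_G$ and an element
$g\in G^\infty$, such that
\[ \phi(\gamma\sigma,\gamma gk)=k_p^{-1}\phi(\sigma,g)\qquad
   (\gamma\in G(F^+),\ k\in K). \]
It is \emph{supported in} a subset of $X_G^K$ if it vanishes on all simplices
whose image misses that subset. The cochains supported in compact sets compute
$H_c^*(X_G^K,A)$. Let $\bbT_G^S=\bbZ_p[K^S\backslash G^S/K^S]$. A double coset
$t=\coprod_ib_iK^S$ acts by $(t\phi)(\sigma,g)=\sum_i\phi(\sigma,gb_i)$. The same
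description applies to $Y$ and $\bbT^S$. All the cohomology groups are finite.

By (K1) we may choose the $b_i$ in $P^S$. The unnormalized Satake transform is
the ring homomorphism
\[ \cS:\bbT_G^S\to\bbT^S,\qquad\cS(t)=\sum_i[\overline{b_i}\,U^S]. \]
Equivariance in Theorem \ref{thm_split} is with respect to $\cS$.

We recall the standard proof of the following lemma.

\begin{lemma}\label{lem_proper}
The map $\iota:Y\to X_G^K$ induced by $M\subset G$ is proper.
\end{lemma}

\begin{proof}
Let $\Omega\subset G(\bbA)$ be compact, and suppose that $m=\gamma g$ with
$m\in M(\bbA)$, $\gamma\in G(F^+)$ and $g\in\Omega$. Then
$\gamma^{-1}e\gamma=geg^{-1}$ is a rational matrix in a fixed compact set of
adelic matrices, so it has finitely many possible values. Thus $\gamma$ lies in
one of finitely many cosets $M(F^+)\gamma_j$. Modulo $M(F^+)$, the element $m$
lies in the compact set $M(\bbA)\cap\bigcup_j\gamma_j\Omega$.
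\end{proof}

\subsection{Pseudo-Eisenstein series}

Let $\phi$ be a compactly supported cochain on $Y$. For a simplex $\sigma$ of
$X_G$, define
\[ \widetilde\phi(\sigma,bk)=k_p^{-1}\phi(\overline\sigma,\overline b)\qquad
   (b\in P^\infty,\ k\in K), \]
and $\widetilde\phi(\sigma,g)=0$ for $g\notin P^\infty K$. This is well defined by
(K2), and it is invariant under $P(F^+)$. We set
\begin{equation}\label{eqn_eis}
\Eis(\phi)(\sigma,g)=\sum_{\gamma\in P(F^+)\backslash G(F^+)}
   \widetilde\phi(\gamma\sigma,\gamma g).
\end{equation}

\begin{lemma}\label{lem_eis}
Formula \eqref{eqn_eis} defines a map of complexes of compactly supported
cochains, and $t\circ\Eis=\Eis\circ\,\cS(t)$ for all $t\in\bbT_G^S$.
\end{lemma}

\begin{proof}
Let $Z=P(F^+)\backslash(X_G\times P^\infty K/K)$. The projection $Z\to Y$ is
proper, because the adelic quotient of a unipotent group is compact. So
$\widetilde\phi$, which is the pullback of $\phi$, is supported in a compact set
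$\Omega\subset Z$. The map $Z\to X_G^K$ is a covering of a union of components,
and \eqref{eqn_eis} sums $\widetilde\phi$ over the lifts of a simplex. Only
finitely many lifts meet $\Omega$, so the sum is finite. It is supported in the
image of $\Omega$, and it commutes with the coboundary.

Now compare $t\widetilde\phi$ with $\widetilde{\cS(t)\phi}$. Both are right
$K$-equivariant. Both vanish outside $P^\infty K$, since this set is stable under
right multiplication by $G^S$, by (K1). They agree on $P^\infty$ by the
definition of $\cS$. So they are equal, and we conclude by summing over $\gamma$.
\end{proof}

\subsection{Restriction to the Levi subgroup}

For $b\in P(\bbA)$, let $\mu(b)$ be the infimum of the $s>0$ such that the set
\[ \{x\in W: b^{-1}x\in s\bbB\times\widehat\Lambda\} \]
spans $W$ over $\bbQ$. This is the last successive minimum of a Euclidean
lattice, so it is positive and continuous in $b$. We have
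$\mu(b)=\mu(\overline b)$, as $b$ and $\overline b$ agree on $W$, and $\mu$
descends to a function on $Y$. A scalar $a\in\bbR_{>0}\subset M_\infty$ acts on
$W$ by $a^{-1}$, so $\mu(ba)=a\mu(b)$. The projection and $\mu$ therefore give a
homeomorphism
\begin{equation}\label{eqn_product}
Y\cong X^U_{\GL_n}\times\bbR_{>0}.
\end{equation}

The next lemma is the key point. It says that $Y$ enters the cuspidal region
$\mu<1$ only in the obvious way.

\begin{lemma}\label{lem_key}
Suppose that $\gamma m=bk$ with $\gamma\in G(F^+)$, $m\in M(\bbA)$,
$b\in P(\bbA)$ and $k\in K_\infty K$. If $\mu(b)<1$, then $\gamma\in P(F^+)$.
\end{lemma}

\begin{proof}
For $g\in G(\bbA)$, let $\Sigma(g)$ be the $\bbQ$-span of
$\{x\in V:g^{-1}x\in\bbB\times\widehat\Lambda\}$. For $x,y$ in this set,
$\psi(x,y)$ is an integer of absolute value less than $1$. So $\Sigma(g)$ is
isotropic. Since $\mu(b)<1$, the space $\Sigma(b)$ contains the Lagrangian $W$,
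and hence equals it. Therefore
\[ \Sigma(m)=\Sigma(\gamma^{-1}bk)=\gamma^{-1}\Sigma(b)=\gamma^{-1}W. \]
The projector $e$ commutes with $m$ and maps $\bbB\times\widehat\Lambda$ into
itself, so it maps $\Sigma(m)$ into itself. This gives
$e(\gamma^{-1}W)\subset\gamma^{-1}W\cap W'$. On the other hand, by (K3),
\[ \gamma^{-1}W_p\cap W'_p=m_p\bigl(k_p^{-1}W_p\cap W'_p\bigr)=0. \]
Thus $e(\gamma^{-1}W)=0$, which means that $\gamma^{-1}W=W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_split}]
By Lemmas \ref{lem_proper} and \ref{lem_eis}, it remains to show that
$\iota^*\circ\Eis$ is the identity on $H_c^*(Y,A)$. Let $Y^0\subset Y$ be the open
set where $\mu<1$. Under \eqref{eqn_product} it is $X^U_{\GL_n}\times(0,1)$, so
$H_c^*(Y^0,A)\to H_c^*(Y,A)$ is an isomorphism. Every class is therefore
represented by a cocycle $\phi$ on $Y$ supported in a compact subset of $Y^0$.

Evaluate \eqref{eqn_eis} at a simplex $\sigma$ of $X_M$ and an element
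$m^\infty\in M^\infty$. Suppose that the term indexed by $\gamma$ is non-zero.
Then $\sigma$ contains a point $m_\infty U_\infty$ such that
$m=(m_\infty,m^\infty)$ satisfies $\gamma m\in bK_\infty K$ for some
$b\in P(\bbA)$ with $\mu(b)<1$. By Lemma \ref{lem_key}, $\gamma\in P(F^+)$. So
only the trivial coset contributes, and
$\Eis(\phi)(\sigma,m^\infty)=\phi(\sigma,m^\infty)$.
\end{proof}

\section{The compactly supported cohomology of the $U(n,n)$ locally symmetric space}
\label{sec_galois}

\subsection{Hecke polynomials}

Let $w\notin S$. On an unramified representation of $M$ with Satake parameters
$a_{w,1},\dots,a_{w,n}$ at $w$, the polynomial $P_w$ takes the value
$\prod_i(1-\alpha_{w,i}X)$, where $\alpha_{w,i}=q_w^{(n-1)/2}a_{w,i}$. Let
$Q_w\in\bbT^S[X]$ be the polynomial with value
$\prod_i(1-q_w^{2n-1}\alpha_{w^c,i}^{-1}X)$.

Similarly, there is a polynomial $P_{G,w}\in\bbT_G^S[X]$ whose value on an
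unramified representation of $G$ is $\prod_{i=1}^{2n}(1-q_w^{(2n-1)/2}b_iX)$. Here
the $b_i$ are the Satake parameters at $w$ of the standard base change to
$\GL_{2n}$; see \cite[\S5.1]{Sch15}. The map $\cS$ is dual to unnormalized
parabolic induction, and the modulus character of $P$ is $|\det|_F^{-n}$ on $M$.
For an induced representation the $b_i$ are thus the numbers $q_w^{-n/2}a_{w,i}$
and $q_w^{n/2}a_{w^c,i}^{-1}$. This gives the familiar identity
\begin{equation}\label{eqn_satake}
\cS(P_{G,w})=P_wQ_w.
\end{equation}

\begin{definition}
An ideal $\mathfrak a\subset\bbT_G^S$ is \emph{Galois} if there is a continuous
$2n$-dimensional determinant $D$ of $G_{F,S}$ over the discrete ring
$\bbT_G^S/\mathfrak a$ with $D(1-X\Frob_w)=P_{G,w}(X)$ for all $w\notin S$.
\end{definition}

An ideal that contains a Galois ideal is Galois. So is a finite intersection of
Galois ideals, by (D3) and the Chebotarev density theorem.

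\subsection{Application to Galois representations}

We postpone the proof of the following theorem to \S\ref{sec_interpolation}.

\begin{theorem}\label{thm_unitary}
Let $K$ be as in \S\ref{sec_groups}, and let $A$ be a finite
$\bbZ_p[K_p]$-module. Then the annihilator of $H_c^*(X_G^K,A)$ in $\bbT_G^S$ is
Galois.
\end{theorem}

\begin{proposition}\label{prop_finite}
Let $A$ be a finite $\bbZ_p[U_p]$-module, let $H$ be either $H_c^*(Y,A)$ or
$H^*(X^U_{\GL_n},A)$, and let $R$ be the image of $\bbT^S$ in $\End(H)$. Then
there is a continuous $n$-dimensional determinant $D$ of $G_{F,S}$ over $R$ with
$D(1-X\Frob_w)=P_w(X)$ for all $w\notin S$.
\end{proposition}

\begin{proof}
First let $H=H_c^*(Y,A)$. Choose a surjection
$\theta:G_{F,S}\to\Gamma=(1+T)^{\bbZ_p}$ that cuts out the cyclotomic
$\bbZ_p$-extension. The element $\theta_w=\theta(\Frob_w)$ depends only on $q_w$,
so $\theta_{w^c}=\theta_w$. It is non-trivial, as $q_w$ is not a root of unity.

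Let $B=\bbZ_p[\Gamma/\Gamma^{p^r}]$. By class field theory, $\theta\circ\det$
gives a character $\eta:M^\infty\to B^\times$ that is trivial on $M(F^+)$ and on
$U^p$. Let $A'=A\otimes_{\bbZ_p}B$, with $U_p$ acting on $B$ through $\eta^{-1}$.
Multiplying cochains by $\eta$ gives an isomorphism $H\otimes B\cong H_c^*(Y,A')$,
under which $T_w^j\otimes\theta_w^j$ corresponds to $T_w^j$. The ring
$R\otimes B$ acts faithfully on $H\otimes B$, because $B$ is free over $\bbZ_p$.

Apply Theorems \ref{thm_split} and \ref{thm_unitary} to $A'$. They show that the
resulting map $\bbT_G^S\to R\otimes B$ has Galois kernel. By \eqref{eqn_satake},
we obtain a determinant over $R\otimes B$ whose value on $1-X\Frob_w$ is
$P_w(\theta_wX)\,Q_w(\theta_w^{-1}X)$. As $r$ varies, these glue by (D3) to a
determinant over $R[[\Gamma]]=R[[T]]$. Its twist $\Delta$ by $\theta^{-1}$
satisfies
\[ \Delta(1-X\Frob_w)=P_w(X)\,Q_w(\theta_w^{-2}X). \]
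Frobenius elements are dense, so Lemma \ref{lem_separate} applies with
$\chi=\theta^{-2}$ and gives $D$.

Now let $H=H^*(X^U_{\GL_n},A)=H^*(Y,A)$. As $M_\infty$ is connected, $Y$ has an
orientation preserved by the Hecke correspondences. By Poincar\'e duality, $H$ is
the Pontryagin dual of $H_c^*(Y,A^\vee)$, and $[UgU]$ is the transpose of
$[Ug^{-1}U]$. This involution of $\bbT^S$ inverts Satake parameters, so it
replaces $\alpha_{w,i}$ by $q_w^{n-1}\alpha_{w,i}^{-1}$. If $D'$ is the
determinant already found for $H_c^*(Y,A^\vee)$, we can therefore take
$D=(D')^\vee\otimes\epsilon^{1-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The complex $R\Gamma(X^U_{\GL_n},L)$ is perfect, and its derived reduction modulo
$\pi^r$ computes $H^*(X^U_{\GL_n},L/\pi^r)$. Let $R_r$ be the image of
$\bbT^S(U,L)$ in the endomorphism ring of this group. By Lemma \ref{lem_derived},
the continuous map $\bbT^S(U,L)\to\prod_rR_r$ is injective. Its source is
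compact, so it is a closed embedding. Proposition \ref{prop_finite} gives a
determinant over each $R_r$, and (D3) glues these to the required $D$. If $\fm$
is non-Eisenstein, then $D$ modulo $\fm$ is the determinant of the absolutely
irreducible representation $\overline\rho_\fm$, and (D4) gives $\rho_\fm$.
\end{proof}

\subsection{The proof of Theorem \ref{thm_unitary}}\label{sec_interpolation}

Pullback to a Sylow pro-$p$ subgroup of $K_p$ is injective on $H_c^*$ and
Hecke-equivariant, so we may assume that $K_p$ is a pro-$p$ group. Put
$d=n[F:\bbQ]$. A symplectic basis of $\Lambda$ gives an embedding of Hodge type
$\Res^{F^+}_\bbQ G\subset\Sp_{2d}$, which takes $K^p$ into the principal
congruence subgroup of level $N$. By Sylow's theorem and the surjectivity of
$\Sp_{2d}(\bbZ)\to\Sp_{2d}(\bbF_p)$, we can choose and order the basis so that
$K_p$ reduces modulo $p$ into the unipotent radical of the upper triangular Borel
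subgroup.

\subsubsection{The results of Scholze}

Let $C$ be the completion of $\overline\bbQ_p\cong\bbC$. The word `almost' refers
to the maximal ideal $\fm_C\subset\cO_C$. For $K'\subset K$ open, let $\cX_{K'}$
be the adic space over $C$ attached to the compactification of $X_G^{K'}$ in
\cite[\S4.1]{Sch15}, namely its closure in the minimal compactification of a
Siegel variety of suitable level. We write $j$ for the inclusion of the
complement of the boundary. The transition maps are finite, and \'etale away from
the boundary. Cohomology of adic spaces means \'etale cohomology.

Let $\Fl$ be the adic Lagrangian Grassmannian of $C^{2d}$. Each of the $2^d$
Lagrangians $J$ spanned by basis vectors has a Pl\"ucker coordinate $s_J$. Let
$\Fl_J\subset\Fl$ be the affinoid of points at whose specialization $s_J$ does not
vanish. We call an open subset \emph{basic} if it has the form
$\{|f|=1\}\subset\Fl_J$, for some $J$ and some $f\in\cO^+(\Fl_J)$.

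\begin{theorem}[Scholze]\label{thm_scholze}\leavevmode
\begin{enumerate}
\item For a finite $\bbZ_p[K_p]$-module $A$, the natural map
\[ H_c^i(X_G^K,A)\otimes_{\bbZ_p}\cO_C\to
   H^i\bigl(\cX_K,j_!(A\otimes_{\bbZ_p}\cO^+)\bigr) \]
is an almost isomorphism.
\item There is a perfectoid space $\cX_\infty\sim\varprojlim_{K'_p}\cX_{K'_pK^p}$
with a $K_p$-equivariant map $\pi_\HT:\cX_\infty\to\Fl$ that is invariant under
the Hecke correspondences away from $p$. If $\Omega\subset\Fl$ is quasi-compact,
open and $K'_p$-stable, then $\pi_\HT^{-1}(\Omega)$ is the preimage of a
quasi-compact open $\cV_{K'_p}(\Omega)\subset\cX_{K'_pK^p}$. We put
\[ \cH_r^i(\Omega)=\varinjlim_{K'_p}H^i\bigl(\cV_{K'_p}(\Omega),j_!\cO^+/p^r\bigr). \]
\item If $\Omega$ is basic, then $\pi_\HT^{-1}(\Omega)$ and its boundary are
affinoid perfectoid, with rings of integral elements $R^+$ and $R_\partial^+$,
say. The group $\cH_r^i(\Omega)$ is almost zero for $i>0$, and $\cH_r^0(\Omega)$
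is almost the kernel of $R^+/p^r\to R_\partial^+/p^r$.
\item Every element of $\fm_C\,\cH_r^0(\Fl_J)$ is killed by a Galois ideal of
$\bbT_G^S$.
\end{enumerate}
\end{theorem}

Part 1 is the primitive comparison theorem \cite[Theorem 3.13]{Sch13}, applied to
the constructible sheaves $j_!(p^aA/p^{a+1}A)$. The other parts are in
\cite{Sch15}. Part 2 is Theorem 4.1.1 there. (The open set descends to level
$K'_p$ because $\pi_\HT$ is pulled back from the Siegel tower, in which each
minimal compactification is a finite group quotient of those of deeper normal
level.) Part 3 is contained in Theorem 4.1.1, Lemma 2.2.9 and the proof of Theorem
4.2.1.

Part 4 combines two results. Give $\bbT_G^S$ the weakest topology for which it
acts $p$-adically continuously on the spaces of holomorphic cusp forms of tame
level $K^p$ and sufficiently divisible scalar weight. The proof of Theorem 4.3.1
shows, using the $s_J$ as Hasse invariants, that every element of
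$\fm_C\otimes\cH_r^0(\Fl_J)$ is killed by an open ideal. Corollary 5.1.11 says
that open ideals are Galois. (Changes of normalization amount to duals and
cyclotomic twists.) As in \cite{NT16}, it is through this corollary that base
change for unitary groups enters the argument.

Say that a $\bbT_G^S\otimes\cO_C$-module $H$ is \emph{almost Galois} if every
element of $\fm_CH$ is killed by a Galois ideal. This property passes to
subquotients, direct sums and filtered colimits. Since $\fm_C^2=\fm_C$, it is
invariant under almost isomorphisms.

\begin{lemma}\label{lem_basic}
If $\Omega$ is basic, then $\cH_r^0(\Omega)$ is almost Galois.
\end{lemma}

\begin{proof}
Write $\Omega=\{|f|=1\}\subset\Fl_J$. Up to almost isomorphism, passing from
$\Fl_J$ to $\Omega$ inverts $f$ in $R^+/p^r$ and in $R_\partial^+/p^r$. By part 3,
the restriction map $\cH_r^0(\Fl_J)[1/f]\to\cH_r^0(\Omega)$ is thus an almost
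isomorphism. By part 2, multiplication by $f$ commutes with $\bbT_G^S$. So the
source is a filtered colimit of copies of $\cH_r^0(\Fl_J)$, and part 4 applies.
\end{proof}

\subsubsection{The end of the proof}

We first construct a $K_p$-stable cover. Put
$\Omega_J=\bigcap_{k\in K_p}k\,\Fl_J$. The set $k\,\Fl_J$ depends only on $k$
modulo $p$, and it meets $\Fl_{J'}$ in the locus $|ks_J/s_{J'}|=1$. Hence the
$\Omega_J$ and all their intersections are basic and $K_p$-stable.

They cover $\Fl$. Indeed, by the Bruhat decomposition, a geometric point of the
special fibre has the form $uJ$ with $u$ upper triangular and unipotent. Its
$K_p$-translates have the same form, with the same $J$. The coordinate $s_J$ of
such a point is a principal minor of $u$, which equals $1$. We obtain a finite
open cover $\mathfrak V=\{\cV_{K_p}(\Omega_J)\}_J$ of $\cX_K$.

Next we resolve the coefficients. For a discrete torsion $\bbZ_p[K_p]$-module
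$B$, let $\cF(B)$ be the sheaf $j_!(B\otimes_{\bbZ_p}\cO^+)$ on $\cX_K$. The
functor $\cF$ is exact, as $\cO^+$ is $p$-torsion free. Let $A\to I^\bullet$ be
the standard resolution by locally constant functions,
$I^b=C^\infty(K_p^{b+1},A)$. Each $I^b$ is coinduced from an abelian $p$-group of
finite exponent, so it is a direct sum of modules $C^\infty(K_p,\bbZ/p^r)$. If
$\Omega$ is an intersection of some of the $\Omega_J$, then
\[ H^i\bigl(\cV_{K_p}(\Omega),\cF(C^\infty(K_p,\bbZ/p^r))\bigr)=\cH_r^i(\Omega). \]
This is Shapiro's lemma: pushforward along the finite transition maps is exact
and commutes with $j_!$, and cohomology on $\cV_{K_p}(\Omega)$ commutes with
filtered colimits.

Let $\check C$ be the total complex of the \v Cech double complex
$\check C^\bullet(\mathfrak V,\cF(I^\bullet))$. Its terms are direct sums of
modules $\cH_r^0(\Omega)$ with $\Omega$ basic. By the almost vanishing in part 3
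of Theorem \ref{thm_scholze}, and by part 1, we have almost isomorphisms
\begin{equation}\label{eqn_cech}
H^i(\check C)\longrightarrow H^i(\cX_K,\cF(A))\longleftarrow
H_c^i(X_G^K,A)\otimes_{\bbZ_p}\cO_C.
\end{equation}

These maps are Hecke-equivariant. To see this, recall that $[KgK]$ is a pullback
followed by a trace, along the two finite maps
$\cX_{K\cap gKg^{-1}}\rightrightarrows\cX_K$. Both operations are defined on the
sheaves $\cF(B)$, naturally in $B$ and compatibly with the map $j_!B\to\cF(B)$:
one takes them on the open part, where the two maps are finite \'etale, and
applies $j_!$. By part 2, each member of $\mathfrak V$ has the same preimage under
the two maps. So $[KgK]$ acts on the complex $\check C$, compatibly with
\eqref{eqn_cech}, and its action on the terms is the usual one on the
$\cH_r^0(\Omega)$.

By Lemma \ref{lem_basic}, the terms of $\check C$ are almost Galois. Hence so is
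its cohomology, and by \eqref{eqn_cech} so is $H\otimes_{\bbZ_p}\cO_C$, where
$H=H_c^*(X_G^K,A)$. The map
\[ H\to\fm_C(H\otimes_{\bbZ_p}\cO_C),\qquad x\mapsto x\otimes p^{1/2}, \]
is Hecke-equivariant, and it is injective, as one checks on cyclic groups. So
each element of $H$ is killed by a Galois ideal. Since $H$ is finite, its
annihilator is Galois. This proves Theorem \ref{thm_unitary}. \qed

\end{document}
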